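\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\veps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{Euclidean distortion for the trace class and Banach lattices\\ via the Mazur map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Any $n$ points of a normed space embed into Hilbert space with distortion $O(\log n)$, and better bounds are known for subsets of $L_p$. We show that the worst-case distortion for the trace class is $(\log n)^{1/2+o(1)}$, that for Banach lattices of cotype $q$ it is at most $(\log n)^{1-1/q+o(1)}$, and that the latter exponent is attained by $\ell_q(\ell_1)$.
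\end{abstract}

\section{Introduction}

Many geometric algorithms begin by embedding their input into Euclidean space, and their guarantees depend on the distortion of this embedding. For a normed space $X$, let $c_2^n(X)$ be the least $D$ such that every set of at most $n$ points of $X$ embeds into $\ell_2$ with distortion $D$. Bourgain \cite{Bo85} proved that $c_2^n(X) = O(\log n)$ for all $X$, and expanders show that this is tight for $\ell_\infty$ \cite{LLR95}. A nearly optimal embedding of a given set can be computed by semidefinite programming \cite{LLR95}, so the difficulty lies in bounding its distortion. The basic problem, which Naor and Ren \cite{NR25} study under the name of Euclidean distortion growth, is to decide for which spaces Bourgain's bound can be improved, and by how much.

For $L_1$, the Hamming cube requires distortion $\Omega(\sqrt{\log n})$ \cite{En69}. Building on the work of Arora, Rao and Vazirani \cite{ARV09}, Arora, Lee and Naor \cite{ALN08} matched this bound up to a factor of $\log\log n$, and Chang, Naor and Ren \cite{CNR24} removed that factor. These proofs rest on the fact that the square root of the $L_1$ metric is Euclidean. For $L_p$ with $2<p<\infty$, where no such fact is available, Naor and Ren \cite{NR25} obtained the bound $(\log n)^{1/2+o(1)}$.

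Much less is understood about the two classical generalizations of these spaces. The first is the trace class $S_1$, the space of matrices under the nuclear norm.\footnote{The nuclear norm of a matrix is the sum of its singular values. It is the usual convex surrogate for rank, and it defines the trace distance between quantum states.} The second is the class of Banach lattices, which includes mixed norms such as $\ell_q(\ell_1)$ and all norms on $\R^d$ that are invariant under changes of sign. Neither $S_1$ nor $\ell_2(\ell_1)$ embeds even coarsely into Hilbert space (see \cite{AKR18,NS16}), so the methods developed for $L_1$ do not apply. For $S_1$, and for general lattices of finite cotype, we know of no published upper bound better than Bourgain's, and of no lower bound larger than $\sqrt{\log n}$.

\paragraph{Our contribution.}
We determine the exponent of $\log n$ in both settings.
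\begin{itemize}
\item
For the trace class, $c_2^n(S_1) = (\log n)^{1/2+o(1)}$ (Theorem \ref{thm:upper}).
\item
For every Banach lattice $X$ of cotype $q<\infty$, $c_2^n(X) \le (\log n)^{1-1/q+o(1)}$ (Theorem \ref{thm:upper}). Hence Bourgain's bound can be improved in a lattice if and only if the lattice has finite cotype.
\item
For every $2 \le q<\infty$, $c_2^n(\ell_q(\ell_1)) = (\log n)^{1-1/q+o(1)}$ (Theorem \ref{thm:lower}). So the previous bound is optimal, and every exponent between $\frac12$ and $1$ occurs.
\end{itemize}
We do not remove the $o(1)$ terms, and for $L_1$ itself the bound of \cite{CNR24} is more precise than ours.

The upper bounds start from an idea of Bartal and Gottlieb \cite{BG15}, introduced for nearest neighbor search in $\ell_p$: the loss incurred by the Mazur map depends on the diameter of the set, so one should apply the map only to subproblems of low diameter. In our problem the diameter can be reduced to a power of $\log n$ times the distance of interest, but a Mazur map into $\ell_2$ would then lose a power of $\log n$. In Section \ref{sec:upper} we therefore use two Mazur maps, with a linear step between them. The first has exponent close to $1$. It loses almost nothing on a low-diameter set, yet it takes us into a uniformly convex space. There we use a Markov chain to split the map into pieces, and apply the second Mazur map to each piece separately. Each piece varies slowly along the chain compared with its own size, and this pays for the second map.

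The lower bound appears in Section \ref{sec:lower}. It is built from the binary code spanned by the lines of a finite affine space. We know of no earlier example of a space whose distortion growth lies strictly between $\sqrt{\log n}$ and $\log n$.

\subsection{Related work}

The use of the Mazur map on bounded sets is due to Bartal and Gottlieb \cite{BG15} and, independently, to Naor and Rabani (see the discussion in \cite{BG15}). Krauthgamer and Petruschka \cite{KP25} applied it to random partitions of $\ell_p$. The closest work to ours is that of Naor and Ren \cite{NR25} and of Krauthgamer, Petruschka and Sapir \cite{KPS25}, who used it recursively to bound the Euclidean distortion of subsets of $\ell_p$ for $p>2$. Our passage from low-diameter sets to general sets follows the same outline as theirs.

Mazur maps for lattices were introduced by Odell and Schlumprecht \cite{OS94} and Chaatit \cite{Ch95}, and the estimates we need for matrices are due to Ricard \cite{Ri15}. Following Matou\v{s}ek \cite{Ma97}, such maps have been used to show that expanders do not embed into lattices of finite cotype or into Schatten classes \cite{Oz04}; see \cite{GJXZ26,Po26} for recent quantitative results. Statements of this kind control distortion on average \cite{Na21,KNT21}, whereas we must control every pair of points. Smoothing a map by the resolvent of a Markov chain goes back to Ball \cite{Ba92}. Inequality (\ref{eq:m2}) below is of the type introduced by Stroock and Varopoulos (see \cite{Va85}).

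Our lower bound uses the Fourier-analytic method of Khot and Naor \cite{KN06} for quotients of the cube. Naor and Schechtman \cite{NS16} studied the distortion of full cubes in $\ell_2(\ell_1)$. The code we use, and the bound on its dimension, come from the lifted codes of Guo, Kopparty and Sudan \cite{GKS13}, and our sampling step is a special case of code sparsification \cite{KhPS24}. Locally decodable codes were earlier applied to Banach spaces by Bri\"et, Naor and Regev \cite{BNR12}.

\subsection{Preliminaries}\label{sec:prelim}

\paragraph{Embeddings.}
A map $f$ has {\em distortion} at most $D$ if, after rescaling, $\|x-y\| \le \|f(x)-f(y)\| \le D\|x-y\|$ for all $x,y$. We write $B_X$ for the unit ball of $X$, and $\|\cdot\|_*$ for the dual norm. The exponent conjugate to $r$ is $r'$. Since the Gaussian kernel is positive definite, there is a map $\gamma$ from $\ell_2$ to its unit sphere with $\langle \gamma(u),\gamma(v)\rangle = e^{-\|u-v\|_2^2/2}$. This map is $1$-Lipschitz.

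\paragraph{Schatten classes.}
The norm $\|x\|_{S_p}$ is the $\ell_p$ norm of the singular values of $x$. A finite subset of $S_1$ can be approximated by finite matrices, and the map $x \mapsto \frac12 \left(\begin{smallmatrix} 0 & x \\ x^* & 0\end{smallmatrix}\right)$ is an isometry. So it suffices to treat self-adjoint $d \times d$ matrices, with bounds that do not depend on $d$.

For real $a$ and $\theta>0$, set $a^{[\theta]} = \sgn(a)|a|^\theta$. We apply this function to vectors coordinate by coordinate, and to self-adjoint matrices through their eigenvalues.

\paragraph{Banach lattices.}
A lattice is {\em $p$-convex}, respectively {\em $q$-concave}, with constant $1$ if
$$
\Big\|\big(\textstyle\sum_i |x_i|^p\big)^{1/p}\Big\|^p \le \sum_i \|x_i\|^p,
\qquad\text{respectively}\qquad
\Big\|\big(\textstyle\sum_i |x_i|^q\big)^{1/q}\Big\|^q \ge \sum_i \|x_i\|^q ,
$$
for all finite families of vectors. The dual of a $q$-concave lattice is $q'$-convex with the same constant. A lattice of cotype $q$ has, for each $\tilde q>q$, an equivalent lattice norm that is $\tilde q$-concave with constant $1$. Conversely, a $q$-concave lattice with $q \ge 2$, such as $\ell_q(\ell_1)$, has cotype $q$. These facts appear in \cite[Sections 1.d and 1.f]{LT79}.

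A $q$-concave lattice is order complete. By Freudenthal's spectral theorem, any finite subset of it can be approximated within the span of finitely many disjoint positive vectors. So it again suffices to treat lattice norms on $\R^d$, with bounds that do not depend on $d$.

\paragraph{Power means.}
For $a,b \ge 0$, let $m_\theta(a,b) = (\frac{a^\theta+b^\theta}{2})^{1/\theta}$. The two-point inequality of Bonami and Beckner \cite{Be75} states that for $1 \le \theta \le 2$,
\begin{equation}\label{eq:twopoint}
m_\theta(a,b)^2 \ \ge\ \Big(\frac{a+b}{2}\Big)^2 + (\theta-1)\Big(\frac{a-b}{2}\Big)^2 .
\end{equation}
Since $\sqrt{1+t} \ge 1+t/3$ for $t \in [0,1]$, and $(a-b)^2 \ge (a+b)(\sqrt a-\sqrt b)^2$, it follows that
\begin{equation}\label{eq:gap}
m_\theta(a,b) - m_1(a,b) \ \ge\ \tfrac{\theta-1}{6}\,(\sqrt a-\sqrt b)^2 .
\end{equation}

\section{Background: The single-scale problem}\label{sec:background}

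A standard way to construct an embedding is to handle one distance scale at a time. We use the following reduction of Arora, Lee and Naor.

\begin{theorem}[{\cite[Section 4]{ALN08}}]\label{thm:aln}
Let $(M,\rho)$ be an $n$-point metric space, and let $C>0$ and $\frac12 \le \theta \le 1$. Suppose that for every $\tau>0$ and $S \subset M$ there is a $1$-Lipschitz map $\Phi: M \to \ell_2$ such that
$$\|\Phi(x)-\Phi(y)\|_2 \ge \frac{\tau}{C(\log |S|)^\theta}
\qquad \text{whenever } x,y \in S \text{ and } \tau \le \rho(x,y) \le 6\tau .$$
Then $M$ embeds into $\ell_2$ with distortion $O(C (\log n)^\theta \log\log n)$.
\end{theorem}

When a single-scale map does not exist, semidefinite duality provides a certificate, as in \cite{LLR95}.

\begin{lemma}\label{lem:dual}
Let $U$ be a finite subset of a normed space, and let $K,\delta>0$. Call a pair $x,y \in U$ {\em far} if $\|x-y\| \ge K$. Suppose that no $1$-Lipschitz map $\psi: U \to \ell_2$ satisfies $\|\psi(x)-\psi(y)\|_2 \ge \delta$ for all far pairs. Then there are symmetric functions $a,b: U \times U \to [0,\infty)$ such that $b$ is a probability distribution on far pairs,
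\begin{equation}\label{eq:length}
\sum_{x,y} a(x,y)\|x-y\|^2 \le \delta^2,
\end{equation}
and for every map $\psi: U \to \ell_2$,
\begin{equation}\label{eq:dom}
\sum_{x,y} b(x,y)\|\psi(x)-\psi(y)\|_2^2 \le \sum_{x,y} a(x,y)\|\psi(x)-\psi(y)\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $k_\psi(x,y) = \|\psi(x)-\psi(y)\|_2^2$. The kernels $k_\psi$ form a convex cone, and those of $1$-Lipschitz maps form a compact convex set. By the minimax theorem, there is a symmetric distribution $b$ on far pairs with $\sum b\,k_\psi \le \delta^2$ for all $1$-Lipschitz $\psi$. The constraints $k_\psi(x,y) \le \|x-y\|^2$ for $x \ne y$ hold strictly when $\psi$ is constant. Hence there are Lagrange multipliers $a \ge 0$, which we may take to be symmetric, such that
$$\sum_{x,y} b(x,y) k_\psi(x,y) \le \delta^2 + \sum_{x,y} a(x,y)\big(k_\psi(x,y) - \|x-y\|^2\big)$$
for all $\psi$. Taking $\psi$ constant gives (\ref{eq:length}). Multiplying $\psi$ by a scalar that tends to infinity gives (\ref{eq:dom}).
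\end{proof}

We will view the weights $a$ as the transition rates of a Markov chain. Naor, Peres, Schramm and Sheffield \cite{NPSS06} proved that for $N \ge 2$, every stationary reversible chain $(Z_k)$ on a finite set and every map $h$ into $\ell_N$ satisfy
$$\E\|h(Z_k)-h(Z_0)\|_N^2 \le 16(N-1)\,k\, \E\|h(Z_1)-h(Z_0)\|_N^2 .$$
For $N = \ln m$, the norms of $\ell_N^m$ and $\ell_\infty^m$ differ by a factor of at most $e$. This gives:

\begin{fact}\label{fact:markov}
Let $m \ge 8$ and $N = \ln m$. For every stationary reversible chain $(Z_k)$ on a finite set, and every map $h$ into $\ell_\infty^m$,
$$\E\|h(Z_k)-h(Z_0)\|_\infty^2 \le 16e^2 N k\, \E\|h(Z_1)-h(Z_0)\|_\infty^2 .$$
\end{fact}

\section{Upper bounds via embedding into uniformly convex spaces}\label{sec:upper}

In this section we prove the upper bounds. Section \ref{sec:mazur} isolates the properties of the two Mazur maps, and verifies them for matrices and for lattices. Section \ref{sec:low} solves the single-scale problem for sets of low diameter, and Section \ref{sec:global} removes the restriction on the diameter.

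\subsection{The Mazur map}\label{sec:mazur}

Let $1<p \le 2 \le r<\infty$ and $A \ge 1$. We call a finite-dimensional normed space $X$ {\em $(p,r,A)$-admissible} if there are a finite-dimensional normed space $Y$, an exponent $s \in (1,r]$, and maps
$$g: B_X \to B_Y, \qquad \varphi: Y \to \ell_2, \qquad J: Y \to Y^*$$
with the following properties. For all $x,y \in B_X$,
\begin{equation}\label{eq:g}
A^{-1}\|x-y\|_X \le \|g(x)-g(y)\|_Y \le A\|x-y\|_X^{1/p},
\end{equation}
and for all $x,y \in Y$,
\begin{align}
\|x-y\|_Y^r &\le A\,(\|x\|_Y+\|y\|_Y)^{r-s}\,\|\varphi(x)-\varphi(y)\|_2^2, \label{eq:m1}\\
\|\varphi(x)-\varphi(y)\|_2^2 &\le A\,\langle x-y,\, Jx-Jy\rangle, \label{eq:m2}\\
\|Jx\|_* &\le A\,\|x\|_Y^{s-1}. \label{eq:m3}
\end{align}
Here $g$ and $\varphi$ are the two Mazur maps, and $J$ plays the role of the duality map of $Y$. We will take $p$ close to $1$, so that $g$ is nearly bi-Lipschitz.

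For matrices we rely on the following theorem of Ricard.

\begin{theorem}[\cite{Ri15}]\label{thm:ricard}
For all $1 \le \alpha,\beta<\infty$ there is a constant $C = C(\alpha,\beta)$ such that self-adjoint matrices $x,y$ of any size in the unit ball of $S_\alpha$ satisfy
$$\|x^{[\alpha/\beta]} - y^{[\alpha/\beta]}\|_{S_\beta} \le C\|x-y\|_{S_\alpha}^{\min\{1,\alpha/\beta\}} .$$
\end{theorem}

\begin{lemma}\label{lem:trace}
For every $1<p \le 2$ there is $A = A(p)$ such that the self-adjoint $d \times d$ matrices under the $S_1$ norm are $(p,2,A)$-admissible for all $d$.
\end{lemma}

\begin{proof}
Let $Y$ be the self-adjoint matrices under the $S_p$ norm, with the pairing $\langle x,y\rangle = \tr(xy)$. Set $s=p$ and
$$g(x) = x^{[1/p]}, \qquad \varphi(x) = x^{[p/2]} \in S_2, \qquad Jx = x^{[p-1]} .$$
Theorem \ref{thm:ricard} with $(\alpha,\beta) = (1,p)$ and $(p,1)$ gives (\ref{eq:g}). With $(\alpha,\beta) = (2,p)$ it gives (\ref{eq:m1}) for $x,y \in B_Y$, in the form $\|x-y\|_{S_p} \le C\|\varphi(x)-\varphi(y)\|_{S_2}$, and the general case follows by scaling. Property (\ref{eq:m3}) holds because $\|Jx\|_{S_{p'}} = \|x\|_{S_p}^{p-1}$.

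It remains to prove (\ref{eq:m2}). For real numbers $\lambda>\mu$, the Cauchy--Schwarz inequality gives
$$\big(\lambda^{[p/2]}-\mu^{[p/2]}\big)^2 = \Big(\frac p2\int_\mu^\lambda |t|^{p/2-1}dt\Big)^2
\le \frac{p^2}{4(p-1)}\,(\lambda-\mu)\big(\lambda^{[p-1]}-\mu^{[p-1]}\big).$$
Let $x = \sum_i \lambda_i P_i$ and $y = \sum_j \mu_j Q_j$ be spectral decompositions. For any real functions $F,G$,
$$\tr\big[(F(x)-F(y))(G(x)-G(y))\big] = \sum_{i,j} \big(F(\lambda_i)-F(\mu_j)\big)\big(G(\lambda_i)-G(\mu_j)\big)\tr(P_iQ_j).$$
Since $\tr(P_iQ_j) \ge 0$, the scalar inequality passes to matrices.
\end{proof}

For lattices, $\varphi$ is the map of \cite{OS94,Ch95}. We need it with sharp exponents, so we give the proof in full. The uniform convexity estimate within the proof is classical \cite[Section 1.f]{LT79}.

\begin{lemma}\label{lem:lattice}
For every $1<p \le 2 \le q<\infty$ there is $A = A(p,q)$ such that every lattice $X = (\R^d,\|\cdot\|_X)$ that is $q$-concave with constant $1$ is $(p,pq,A)$-admissible.
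\end{lemma}

\begin{proof}
Set $r = s = pq$, and let $Y$ be $\R^d$ with the norm $\|y\| = \|\,|y|^p\|_X^{1/p}$. By the definitions, $Y$ is $p$-convex and $r$-concave with constants $1$, and so $Y^*$ is $r'$-convex with constant $1$. All products, powers and means of vectors below are taken coordinate by coordinate.

Let $g(x) = x^{[1/p]}$. In each coordinate,
$$|g(x)-g(y)|^p \le 2^{p-1}|x-y| \qquad\text{and}\qquad |x-y| \le p\,|g(x)-g(y)|\,(|x|+|y|)^{1/p'} .$$
The first inequality gives the upper bound in (\ref{eq:g}). The second gives the lower bound, by H\"older's inequality $\|u^{1/p}v^{1/p'}\|_X \le \|u\|_X^{1/p}\|v\|_X^{1/p'}$ for $u,v \ge 0$.

We first define $J$ and $\varphi$ on non-negative vectors. For $x \ge 0$, choose $J_0x \in Y^*$ with $\|J_0x\|_* = \|x\|^{r-1}$ and $\langle x,J_0x\rangle = \|x\|^r$. We may take $J_0x$ to be non-negative and to vanish outside the support of $x$. Set $\varphi_0(x) = (x \cdot J_0x)^{1/2} \in \ell_2^d$.

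Fix $x,y \ge 0$, and write
$$u = J_0x, \qquad v = J_0y, \qquad \beta(x,y) = \langle x-y,\,u-v\rangle, \qquad \Omega = \tfrac12(\|x\|^r+\|y\|^r).$$
The convexity properties of $Y$ and $Y^*$, together with $p \le r$, give
\begin{equation}\label{eq:means}
\|m_p(x,y)\| \le \Omega^{1/r} \qquad\text{and}\qquad \|m_{r'}(u,v)\|_* \le \Omega^{1/r'} .
\end{equation}
We prove three estimates.

First, in each coordinate $(x-y)(u-v) = xu+yv-xv-yu \le (\sqrt{xu}-\sqrt{yv})^2$, by the inequality of arithmetic and geometric means. Hence
\begin{equation}\label{eq:l1}
\beta(x,y) \le \|\varphi_0(x)-\varphi_0(y)\|_2^2 .
\end{equation}

Second, (\ref{eq:means}) gives
$$\langle m_p(x,y),\, m_{r'}(u,v)\rangle \le \Omega = \tfrac12\big(\langle x,u\rangle+\langle y,v\rangle\big) = \langle m_1(x,y),\, m_1(u,v)\rangle + \tfrac14\beta(x,y).$$
Let $\theta = \min\{p,r'\}$. Applying (\ref{eq:gap}) to both means on the left, we obtain
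$$\tfrac14\beta(x,y) \ge \tfrac{\theta-1}{12}\sum_i\Big[(\sqrt{x_i}-\sqrt{y_i})^2(u_i+v_i) + (x_i+y_i)(\sqrt{u_i}-\sqrt{v_i})^2\Big].$$
The term in brackets is at least $\frac12(\sqrt{x_iu_i}-\sqrt{y_iv_i})^2$. Hence
\begin{equation}\label{eq:l2}
\|\varphi_0(x)-\varphi_0(y)\|_2^2 \le \tfrac{6}{\theta-1}\,\beta(x,y).
\end{equation}

Third, let $z = \frac{x+y}{2}$ and $h = \sqrt{p-1}\cdot\frac{x-y}{2}$. By (\ref{eq:twopoint}) we have $(z^r+|h|^r)^{1/r} \le (z^2+h^2)^{1/2} \le m_p(x,y)$. So $r$-concavity and (\ref{eq:means}) give $\|z\|^r+\|h\|^r \le \Omega$. On the other hand, $ru$ and $rv$ are subgradients of $\|\cdot\|^r$ at $x$ and $y$. Averaging the two subgradient inequalities at $z$ gives $\|z\|^r \ge \Omega - \frac r4\beta(x,y)$. Hence
\begin{equation}\label{eq:l3}
\|x-y\|^r \le \tfrac r4\, 2^r (p-1)^{-r/2}\,\beta(x,y).
\end{equation}

For a general vector $x = x^+-x^-$, set $Jx = J_0x^+ - J_0x^-$ and $\varphi(x) = (\varphi_0(x^+),\varphi_0(x^-))$. Then (\ref{eq:m3}) is immediate. Property (\ref{eq:m1}) follows from (\ref{eq:l3}), (\ref{eq:l1}) and $\|x-y\| \le \|x^+-y^+\|+\|x^--y^-\|$. Finally, $\langle x^\pm, J_0x^\mp\rangle = 0$ for every $x$, and therefore
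\begin{align*}
\langle x-y,\,Jx-Jy\rangle = {}& \beta(x^+,y^+)+\beta(x^-,y^-)\\
&+\langle x^+,J_0y^-\rangle+\langle y^+,J_0x^-\rangle+\langle x^-,J_0y^+\rangle+\langle y^-,J_0x^+\rangle .
\end{align*}
The last four terms are non-negative, so (\ref{eq:l2}) implies (\ref{eq:m2}).
\end{proof}

\subsection{Sets of low diameter}\label{sec:low}

The next lemma is the main step. Its bound depends only on the size of a net of the set, as Theorem \ref{thm:aln} requires.

\begin{lemma}\label{lem:low}
For all $p,r,A$ there is a constant $c \in (0,\frac18]$ with the following property. Let $X$ be $(p,r,A)$-admissible, let $m \ge 8$ and $0<K \le 1$, and set
$$N = \ln m, \qquad \delta = c\,\big(K^{pr}/N\big)^{p/2} .$$
Let $U \subset B_X$ be finite, and suppose that every point of $U$ is within distance $\delta$ of a set $S \subset U$ of size at most $m$. Then there is a $1$-Lipschitz map $\psi: U \to \ell_2$ such that
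$$\|\psi(x)-\psi(y)\|_2 \ge \delta \qquad\text{whenever } x,y \in U \text{ and } \|x-y\| \ge K .$$
\end{lemma}

\begin{proof}
Suppose that there is no such map, and take $a,b$ from Lemma \ref{lem:dual}. Below, $C$ denotes constants that depend only on $p,r,A$. Set
$$\eta = N\delta^{2/p} = c^{2/p}K^{pr} \le 1 .$$
Define a probability distribution on $U$ by $\pi(x) = \frac12\big(\sum_y b(x,y)+\frac{1}{|U|}\big)$. For a function $w: U \to Y$ and $\sigma \ge 1$, define
$$[w]_\sigma = \Big(\sum_x \pi(x)\|w(x)\|^\sigma\Big)^{1/\sigma}, \qquad
D(w) = \sum_{x,y} b(x,y)\|w(x)-w(y)\|,$$
$$\cL w(x) = \frac{1}{\pi(x)}\sum_y a(x,y)\big(w(x)-w(y)\big).$$
Since $b$ is symmetric and its marginals are at most $2\pi$,
\begin{equation}\label{eq:marg}
D(w) \le \sum_{x,y} b(x,y)\big(\|w(x)\|+\|w(y)\|\big) \le 4[w]_1 \le 4[w]_r .
\end{equation}
As $b$ is supported on far pairs, (\ref{eq:g}) gives $D(g) \ge K/A$. We will contradict this.

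\medskip\noindent{\em Slowly varying functions.}
We claim that every $w: U \to Y$ satisfies
\begin{equation}\label{eq:landau}
D(w) \le C\,[w]_r^{1-1/r}\,[\cL w]_r^{1/r} .
\end{equation}
Let $F = \sum_{x,y} b(x,y)\|\varphi(w(x))-\varphi(w(y))\|_2^2$. We apply (\ref{eq:dom}) to $\varphi \circ w$, and then use (\ref{eq:m2}), the symmetry of $a$, (\ref{eq:m3}) and H\"older's inequality:
\begin{align*}
F &\le A\sum_{x,y} a(x,y)\big\langle w(x)-w(y),\, Jw(x)-Jw(y)\big\rangle
= 2A\sum_x \pi(x)\big\langle \cL w(x),\, Jw(x)\big\rangle\\
&\le 2A^2\,[\cL w]_s\,[w]_s^{s-1} \le 2A^2\,[\cL w]_r\,[w]_r^{s-1} .
\end{align*}
By (\ref{eq:m1}) and H\"older's inequality with exponents $r$ and $r'$,
$$D(w) \le (AF)^{1/r}\Big(\sum_{x,y} b(x,y)\big(\|w(x)\|+\|w(y)\|\big)^{\frac{r-s}{r-1}}\Big)^{1/r'}
\le (AF)^{1/r}\,(4[w]_r)^{1-s/r}.$$
The last step uses Jensen's inequality and (\ref{eq:marg}). Together, the two displays give (\ref{eq:landau}).

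\medskip\noindent{\em Smoothing.}
Choose $\kappa$ so large that $P = I-\cL/\kappa$ is a stochastic matrix. It is reversible with respect to $\pi$. Let $(Z_k)$ be the corresponding stationary chain. By (\ref{eq:length}), $\E\|Z_1-Z_0\|^2 \le \delta^2/\kappa$.

For $t \ge 1$, let $T$ be an independent geometric random variable on $\{0,1,2,\ldots\}$ with mean $\kappa t$, and set
$$g_t(x) = \E[\,g(Z_T) \mid Z_0 = x\,].$$
Summing the geometric series shows that $g_t = (I+t\cL)^{-1}g$. Thus $g_t$ takes values in $B_Y$, and
\begin{equation}\label{eq:res}
\cL g_t = (g-g_t)/t .
\end{equation}

To bound $g-g_t$, consider the map $h(x) = (\|x-z\|)_{z \in S}$ into $\ell_\infty^m$. Since every point of $U$ is within $\delta$ of $S$,
$$\|h(x)-h(y)\|_\infty \le \|x-y\| \le \|h(x)-h(y)\|_\infty+2\delta \qquad (x,y \in U).$$
So Fact \ref{fact:markov} gives
$$\E\|Z_T-Z_0\|^2 \le 8\delta^2+32e^2N\cdot\kappa t\cdot\delta^2/\kappa \le 250\,Nt\delta^2 .$$
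We now use the upper bound in (\ref{eq:g}), and the fact that $g$ takes values in $B_Y$. By Jensen's inequality,
\begin{equation}\label{eq:err}
[g-g_t]_r^r \le 2^{r-2}\,\E\|g(Z_T)-g(Z_0)\|^2 \le 2^{r-2}A^2\,(250\,Nt\delta^2)^{1/p} \le Ct\eta .
\end{equation}

\medskip\noindent{\em Summing the pieces.}
Let $k = \lceil \log_2(1/\eta)\rceil$, and write
$$g = (g-g_1)+\sum_{j=0}^{k-1} w_j+g_{2^k}, \qquad\text{where } w_j = g_{2^j}-g_{2^{j+1}} .$$
For the first term, (\ref{eq:marg}) and (\ref{eq:err}) give $D(g-g_1) \le C\eta^{1/r}$. For the middle terms, (\ref{eq:res}) and (\ref{eq:err}) give
$$[w_j]_r \le C(2^j\eta)^{1/r} \qquad\text{and}\qquad [\cL w_j]_r \le C\,2^{-j}(2^j\eta)^{1/r},$$
so $D(w_j) \le C\eta^{1/r}$ by (\ref{eq:landau}). For the last term, $[g_{2^k}]_r \le 1$ and $[\cL g_{2^k}]_r \le 2\cdot 2^{-k} \le 2\eta$, so (\ref{eq:landau}) again gives $D(g_{2^k}) \le C\eta^{1/r}$. Since $D$ is a seminorm and $p>1$,
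$$K/A \le D(g) \le C(k+2)\,\eta^{1/r} \le C\eta^{1/(pr)} = C\,c^{2/(p^2r)}K .$$
This is false when $c$ is small enough.
\end{proof}

\subsection{Euclidean embedding via the Mazur map}\label{sec:global}

We now cover an arbitrary set by balls of low diameter, and combine the resulting maps with exponential weights.

\begin{corollary}\label{cor:scale}
Let $X$ be $(p,r,A)$-admissible, and set $\theta = \frac{p^2+p}{2}-\frac1r$. Let $S \subset M \subset X$ be finite sets, and let $\tau>0$. There is a $1$-Lipschitz map $\Phi: M \to \ell_2$ such that
$$\|\Phi(x)-\Phi(y)\|_2 \ge \frac{\tau}{C(\log|S|)^\theta} \qquad\text{whenever } x,y \in S \text{ and } \tau \le \|x-y\| \le 6\tau,$$
where $C$ depends only on $p,r,A$.
\end{corollary}

\begin{proof}
We may assume that $|S| \ge 2$. Let $m = \max\{|S|,8\}$ and $N = \ln m \le 3\ln|S|$. Set
$$R = 12\tau N^{1/r}, \qquad K = \frac{\tau}{2R} = \frac{N^{-1/r}}{24}, \qquad \Delta = 2R\delta,$$
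where $\delta$ is as in Lemma \ref{lem:low}. Then $\delta = c_1N^{-(p^2+p)/2}$ for a constant $c_1 = c_1(p,r,A) \le \frac18$. So $\delta N \le \frac18$, $\Delta \le R$, and $\Delta = 24c_1\tau N^{-\theta}$.

For each $z \in S$, let $S_z = \{x \in S: \|x-z\| \le R\}$ and $U_z = \{x \in M: \dist(x,S_z) \le \Delta\}$. The set $U_z$ lies in the ball of radius $2R$ around $z$. After translating and rescaling, Lemma \ref{lem:low} gives a $1$-Lipschitz map $\psi_z: U_z \to \ell_2$ that sends pairs at distance at least $\tau$ to pairs at distance at least $\Delta$. Define
$$\Phi_z(x) = \big(\Delta-\dist(x,S_z)\big)\,\gamma\big(\psi_z(x)/\Delta\big) \quad\text{for } x \in U_z,$$
and $\Phi_z(x) = 0$ for all other $x \in M$. Here $\gamma$ is the Gaussian map of Section \ref{sec:prelim}. The map $\Phi_z$ is $2$-Lipschitz on $M$, and its values have norm at most $\Delta$. If $x,y \in S_z$ and $\|x-y\| \ge \tau$, then $\Phi_z(x)$ and $\Phi_z(y)$ have norm exactly $\Delta$, and their inner product lies in $[0,e^{-1/2}\Delta^2]$.

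Let $\lambda = 2\ln(2m)/R$, and define a unit vector $\alpha(x) \in \R^S$ with positive coordinates by
$$\alpha_z(x)^2 = \frac{e^{-\lambda\|x-z\|}}{\sum_{z' \in S} e^{-\lambda\|x-z'\|}} .$$
We have $|\ln\alpha_z(x)-\ln\alpha_z(y)| \le \lambda\|x-y\|$ for every $z$. Therefore
$$\|\alpha(x)-\alpha(y)\|_2 \le \min\{e^{\lambda\|x-y\|}-1,\ 2\} \le 2\lambda\|x-y\| .$$
Let $\Psi(x) = (\alpha_z(x)\Phi_z(x))_{z \in S}$. Its Lipschitz constant is at most $2+2\lambda\Delta$. This is at most $4$, because $\lambda\Delta = 4\delta\ln(2m) \le 8\delta N \le 1$.

Now let $x,y \in S$ satisfy $\tau \le \|x-y\| \le 6\tau$, and call $z \in S$ {\em near} if $\|x-z\| \le R/2$. The denominator of $\alpha_z(x)^2$ is at least $1$, and $me^{-\lambda R/2} = \frac12$. So the near points carry at least half of the sum $\sum_z \alpha_z(x)^2 = 1$. If $z$ is near, then $x,y \in S_z$, because $6\tau \le R/2$. In that case the distance from $\Phi_z(x)$ to the line spanned by $\Phi_z(y)$ is at least $\Delta\sqrt{1-e^{-1}}$. Hence
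$$\|\Psi(x)-\Psi(y)\|_2^2 \ge \sum_{z \text{ near}} \alpha_z(x)^2\,(1-e^{-1})\,\Delta^2 \ge \Delta^2/4 .$$
The map $\Phi = \Psi/4$ is as required.
\end{proof}

Combining this corollary with Theorem \ref{thm:aln} gives our upper bounds.

\begin{theorem}\label{thm:upper}
For every $\veps>0$ the following hold.
\begin{itemize}
\item
The trace class satisfies $c_2^n(S_1) = O_\veps\big((\log n)^{1/2+\veps}\big)$.
\item
Every Banach lattice $X$ of cotype $q \in [2,\infty)$ satisfies $c_2^n(X) = O_{X,\veps}\big((\log n)^{1-1/q+\veps}\big)$.
\end{itemize}
\end{theorem}

\begin{proof}
By Section \ref{sec:prelim}, it suffices to treat self-adjoint matrices, and lattices on $\R^d$ that are $\tilde q$-concave with constant $1$, where $\tilde q>q$ is as close to $q$ as we wish. By Lemmas \ref{lem:trace} and \ref{lem:lattice}, these spaces are $(p,r,A)$-admissible for every $p \in (1,2]$, with $r=2$ and $r = p\tilde q$ respectively, and with $A$ independent of the dimension.

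The exponent $\theta = \frac{p^2+p}{2}-\frac1r$ is at least $\frac12$. As $p \to 1$ and $\tilde q \to q$, it tends to $\frac12$ in the first case and to $1-\frac1q$ in the second. Fix $p$ and $\tilde q$ so that $\theta \le 1$ and $\theta$ is within $\veps/2$ of this limit. Corollary \ref{cor:scale} and Theorem \ref{thm:aln} then give distortion $O((\log n)^\theta\log\log n)$.
\end{proof}

The diagonal matrices in $S_1$ form a copy of $\ell_1$, so $c_2^n(S_1) = \Omega(\sqrt{\log n})$ \cite{En69}, and the first exponent is optimal. A space without finite cotype contains the spaces $\ell_\infty^d$ uniformly \cite{MP76}, and hence contains all finite metric spaces with bounded distortion. So a Banach lattice $X$ satisfies $c_2^n(X) = o(\log n)$ exactly when it has finite cotype.

\section{Lower bounds via embedding of codes into $\ell_q(\ell_1)$}\label{sec:lower}

In this section we show that the exponent $1-\frac1q$ is optimal. We construct a set with two kinds of edges, short and long, such that under any map into $\ell_2$ the long edges are on average at most a constant times longer than the short ones.

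\subsection{The code spanned by lines}

Fix an integer $k \ge 2$. Let $\F$ be the field with $Q = 2^t$ elements, and let $V = \F^k$ and $L = |V| = Q^k$. Let $W \subset \F_2^V$ be the span over $\F_2$ of the indicator vectors of all affine lines in $V$. We identify vectors in $\F_2^V$ with subsets of $V$. The space $W$ is invariant under translations of $V$. It contains the set $V$ itself, which is a disjoint union of parallel lines.

The following lemma is from \cite{GKS13}. We include its short proof.

\begin{lemma}\label{lem:dim}
Let $b = \lceil\log_2(2k)\rceil$. Then $\dim W \le L\,(1-2^{-kb})^{\lfloor t/b\rfloor}$.
\end{lemma}

\begin{proof}
Write each exponent vector $a \in \{0,\ldots,Q-1\}^k$ in binary, using $t$ digits per entry. Call $a$ {\em good} if there are $b$ consecutive digit positions in which all of $a_1,\ldots,a_k$ are zero. Considering $\lfloor t/b\rfloor$ disjoint blocks of positions shows that at most $L(1-2^{-kb})^{\lfloor t/b\rfloor}$ vectors are not good.

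We claim that if $a$ is good, then the monomial $\prod_i x_i^{a_i}$ sums to zero over every line $\{x+\zeta y: \zeta \in \F\}$. In characteristic $2$, the product $\prod_i(x_i+\zeta y_i)^{a_i}$ is a linear combination of powers $\zeta^{e_1+\cdots+e_k}$, where $e_i$ has ones only in positions where $a_i$ has ones. The sum $\sum_{\zeta \in \F}\zeta^{E}$ vanishes unless $E$ is a positive multiple of $Q-1$.

Suppose that $E = e_1+\cdots+e_k$ is positive. Multiplication by $2$ modulo $Q-1$ rotates the $t$ digits cyclically. So for some $j$ we have $2^jE \equiv e_1'+\cdots+e_k'$ modulo $Q-1$, where each $e_i'$ is a rotation of $e_i$ whose top $b$ digits are zero. Then $0<\sum_i e_i'<k\,2^{t-b} \le Q/2$. Hence $E$ is not a multiple of $Q-1$, and the claim follows.

The monomials are linearly independent as functions on $V$. So the rank over $\F$ of the incidence matrix of lines and points is at most the number of vectors that are not good. This rank equals the rank over $\F_2$, which is $\dim W$.
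\end{proof}

Since $W$ has small dimension, a single set splits all of its members evenly.

\begin{lemma}\label{lem:split}
If $t$ is large enough in terms of $k$, there is a set $H \subset V$ such that
$$\tfrac14|w| \le |w \cap H| \le \tfrac34|w| \qquad\text{for all } w \in W .$$
\end{lemma}

\begin{proof}
Let $\mu = L/\dim W$. By Lemma \ref{lem:dim}, $\mu$ grows exponentially in $t$, whereas $\log_2 L = kt$.

Choose a set $I \subset V$ of size $\dim W$ such that each $w \in W$ is determined by $w \cap I$. Every translate of $I$ has the same property. The average of $|w \cap (I+x)|$ over $x \in V$ is $|w|/\mu$. A non-empty $w \in W$ meets every translate, so $|w| \ge \mu$. If $|w|<(j+1)\mu$ for an integer $j \ge 1$, then $w$ meets some translate in at most $j$ points, and is determined by that translate and those points. So there are at most $L(L+1)^j \le (2L)^{2j}$ such sets $w$.

Put each point of $V$ into $H$ independently with probability $\frac12$. By Hoeffding's inequality, the conclusion fails for a given $w$ with probability at most $2e^{-|w|/8}$. Grouping the non-empty sets $w$ according to $j = \lfloor|w|/\mu\rfloor$, the total probability of failure is at most $\sum_{j \ge 1} 2(2L)^{2j}e^{-j\mu/8}$. This is less than $1$ for large $t$.
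\end{proof}

\subsection{Distortion of the code}

Each point of $V$ lies on $\nu = \frac{L-1}{Q-1} \ge L^{1-1/k}$ lines. To each $v \in \F_2^V$ we assign a zero-one matrix $x(v)$ with $|H|$ rows and $\nu$ columns. The entries of row $z \in H$ are indexed by the lines through $z$, and the entry for a line is the parity of $v$ on that line. We view $x(v)$ as a point of $\ell_q(\ell_1)$, whose norm is the $\ell_q$ norm of the $\ell_1$ norms of the rows. Let $M = \{x(v): v \in \F_2^V\}$, so that $|M| \le 2^L$.

\begin{lemma}\label{lem:dist}
Every embedding of $M$ into $\ell_2$ has distortion at least $\frac13L^{1-1/k-1/q}$.
\end{lemma}

\begin{proof}
Let $e_z$ be the indicator vector of the point $z \in V$. There are two kinds of edges.
\begin{itemize}
\item
If $z \in H$, then adding $e_z$ to $v$ flips every entry of row $z$. So $\|x(v+e_z)-x(v)\| \ge \nu$.
\item
If $z \notin H$, then adding $e_z$ flips exactly one entry of each row, because two distinct points lie on exactly one line. So $\|x(v+e_z)-x(v)\| = |H|^{1/q} \le L^{1/q}$.
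\end{itemize}
Let $\psi: M \to \ell_2$ be non-contractive and $D$-Lipschitz, and set $f(v) = \psi(x(v))$. The function $f$ depends only on the parities of $v$ on lines, so its Fourier expansion on $\F_2^V$ is supported on $W$. By Parseval's identity, every set $G \subset V$ satisfies
$$\sum_{z \in G}\E_v\|f(v+e_z)-f(v)\|_2^2 = 4\sum_{w \in W}|w \cap G|\,\|\hat f(w)\|_2^2 .$$
Lemma \ref{lem:split} gives $|w \cap H| \le 3|w \setminus H|$ for all $w \in W$. Comparing $G=H$ with $G = V \setminus H$, we obtain
$$|H|\,\nu^2 \le 3\,|V \setminus H|\,D^2L^{2/q} .$$
Lemma \ref{lem:split} with $w=V$ gives $|V \setminus H| \le 3|H|$. Hence $D \ge \frac13\nu L^{-1/q}$.
\end{proof}

\begin{theorem}\label{thm:lower}
For every $2 \le q<\infty$, we have $c_2^n(\ell_q(\ell_1)) = (\log n)^{1-1/q+o(1)}$.
\end{theorem}

\begin{proof}
The upper bound is a case of Theorem \ref{thm:upper}. For the lower bound, fix $k$. Given a large $n$, choose the largest $t$ for which $L = 2^{kt} \le \log_2 n$. Then $|M| \le n$ and $L \ge 2^{-k}\log_2 n$. By Lemma \ref{lem:dist}, $c_2^n(\ell_q(\ell_1)) = \Omega_k((\log n)^{1-1/q-1/k})$. Since $k$ is arbitrary, the theorem follows.
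\end{proof}

\paragraph{Comment.}
The set $M$ lies in dimension at most $L^2 \le (\log_2 n)^2$. Lemma \ref{lem:dist} holds also for $q=\infty$, and so Bourgain's bound is nearly tight already for norms of polylogarithmic dimension. Expanders cannot show this, because embedding an $n$-vertex expander into such a norm requires distortion $\Omega(\log n/\log\log n)$ \cite{Na21}. It remains open whether $c_2^n(S_1) = O(\sqrt{\log n})$.

\end{document}
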